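\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newtheorem{innerthm}{Theorem}
\newenvironment{reptheorem}[1]{%
  \renewcommand\theinnerthm{\ref*{#1}}\innerthm}{\endinnerthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{The growth rate of Schur numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Schur number $S(k)$ is the largest $N$ for which $\{1,\dots,N\}$ can be $k$-colored with no monochromatic solution of $x+y=z$.
We prove that
\[
S(k)\ge (4-o(1))^k .
\]
The best previous base was $380^{1/5}\approx 3.28$, found by computer search.
Our construction is explicit and can be checked by hand.
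It reserves one color in every digit, lifts the reserved digits to extra coordinates, and colors all of these coordinates at once with logarithmically many colors.

Erd\H{o}s asked whether $S(k)$ is at most exponential in $k$, and we do not settle this question.
We do settle its analogue for the equation $x+2y=z$, where a similar lift gives a $k$-coloring of an interval of length $k^{(1/10-o(1))k}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A subset $A$ of an abelian group is \textit{sum-free} if there are no $x,y,z\in A$, distinct or not, with $x+y=z$.
The \textit{Schur number} $S(k)$ is the largest $N$ such that $\{1,\dots,N\}$ is a union of $k$ sum-free sets.
Its known values are $1$, $4$, $13$, $44$ and $160$, for $k=1,\dots,5$, the last being due to Heule~\cite{Heule}.
In general, Schur~\cite{Schur} showed that
\[
\frac{3^k-1}{2}\le S(k)<e\,k!.
\]
Abbott and Hanson~\cite{AH} proved that $2S(k)+1$ is supermultiplicative, so the \textit{growth rate}
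\[
\gamma=\lim_{k\to\infty}S(k)^{1/k}
\]
exists, possibly with the value $\infty$.
Erd\H{o}s asked for the order of growth of $S(k)$, and in particular whether $\gamma$ is finite (see \cite[Problem 483]{Bloom}).

Lower bounds on $\gamma$ have risen slowly from Schur's value $3$.
The steps include $89^{1/4}\approx3.07$ by Abbott and Moser~\cite{AM}, $321^{1/5}\approx3.17$ by Exoo~\cite{Exoo}, and $1073^{1/6}\approx3.20$ by Fredricksen and Sweet~\cite{FS}.
Rowley~\cite{Rowley} then introduced \textit{templates}, which are periodic colorings with one special class.
A computer search for templates led Ageron et al.~\cite{Ageron} to
\[
\gamma\ge380^{1/5}\approx3.28,
\]
which is, to our knowledge, the current record.
The recent papers \cite{Bengone,Chen} improve $S(6)$, $S(8)$ and $S(13)$, but not this constant.

Schur numbers are related to the multicolor Ramsey numbers of the triangle by $R(3;k)\ge S(k)+2$.
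OpenAI~\cite{OpenAI} recently proved that $R(3;k)$ is superexponential in $k$, and Steiner~\cite{Steiner} extended this to every fixed odd cycle.
In those colorings the color of an edge is not determined by the difference of its endpoints, so they give no lower bound on $S(k)$.

\textit{In this paper}, we raise the lower bound on $\gamma$ to $4$.

\begin{theorem}\label{thm:main}
As $k\to\infty$,
\[
S(k)\ge 4^{\,k-O(k/\log k)}.
\]
In particular, $\gamma\ge4$.
\end{theorem}

This falls short of deciding whether $\gamma$ is finite.

The proof builds on the ``reserved color'' and scalar ``lift'' of Bishnoi, Cames van Batenburg and Ravi~\cite[Lemma 2]{BCR}, which they used to color finite projective spaces.
They color a quotient space, withhold one of its colors, and give each vector of the withheld class a scalar.
This scalar behaves linearly on the lines that matter, and it is passed as an extra coordinate to the next stage of a recursion.
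The special class of a template in \cite{Rowley,Ageron} is likewise passed to the next stage.

We apply the same step to each digit of an integer, but we keep the lifted scalars aside and color them together at the end.
The number of colors this takes is only logarithmic in the number of digits, provided the reserved class is \textit{ranked}: a sum must have higher rank than at least one of its summands.
A ranked set may contain both positive and negative numbers, and this freedom is the source of the improvement.
We define ranked templates in Section~\ref{sec:recursion} and prove the following.

\begin{theorem}\label{thm:template}
If there is a ranked template of width $n$ and height $h$ with $b$ colors, then for every $M\ge1$,
\[
S\bigl(bM+\lceil 2^{h+1}\ln(2M)\rceil\bigr)\ge n^M-1 .
\]
Consequently, $\gamma\ge n^{1/b}$.
\end{theorem}

Theorem~\ref{thm:main} then follows from a family of ranked templates with $b$ colors and width $3\cdot4^{b-1}$.
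The case $b=2$ already gives $\gamma\ge\sqrt{12}\approx3.46$.
Sorting integers by a statistic of their digits is an old device, going back to the progression-free sets of Salem and Spencer~\cite{SS} and Behrend~\cite{Behrend}.

\textit{Beyond Schur's equation}, the same plan answers the question of Erd\H{o}s for a neighboring equation.
Let $S'(k)$ be the largest $N$ such that $\{1,\dots,N\}$ has a $k$-coloring with no monochromatic solution of $x+2y=z$.
Sanders~\cite{Sanders} proved that $S'(k)\le\exp(k^2\log^{O(1)}k)$, while the lower bounds that we know of are exponential.

\begin{theorem}\label{thm:rado}
For every integer $d\ge2$, we have $S'(5d)\ge\lfloor (d/2)^{d/2}\rfloor$.
Hence $S'(k)\ge k^{(1/10-o(1))k}$.
\end{theorem}

The rest of the paper has four sections.
Section~\ref{sec:recursion} contains the proof of Theorem~\ref{thm:template}.
In Section~\ref{sec:templates} we construct the templates and deduce Theorem~\ref{thm:main}.
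Section~\ref{sec:rado} treats the equation $x+2y=z$, and Section~\ref{sec:conclusion} collects some open problems.

\section{General lower bounds from a reserved color}\label{sec:recursion}

We write $\Z_n$ for $\Z/n\Z$.
Let $U$ be a finite set of integers containing $0$.
We call $U$ \textit{ranked of height $h$} if there is a map $\rho:U\to\{0,1,\dots,h\}$, vanishing exactly at $0$, such that
\begin{equation}\label{eq:rank}
\rho(u+v)>\min\{\rho(u),\rho(v)\}
\qquad\text{whenever } u,v,u+v\in U \text{ and }(u,v)\ne(0,0).
\end{equation}
Note that a ranked set cannot contain both $u$ and $-u$ for any $u\neq0$.

A \textit{ranked template} of width $n$ and height $h$ with $b$ colors consists of sum-free sets $A_0,\dots,A_{b-1}\subseteq\Z_n$ and a set $U\subseteq\Z$ that is ranked of height $h$, subject to two conditions.
\begin{itemize}
\item[(T1)] Every residue modulo $n$ lies in some $A_j$ or is the residue of an element of $U$.
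\item[(T2)] If $u,v,w\in U$ and $u+v\equiv w \pmod n$, then $u+v=w$.
\end{itemize}
We call the residues of the elements of $U$ \textit{reserved}.
By (T2) with $v=0$, each reserved residue has exactly one representative in $U$, which we call its \textit{lift}.
The sets $A_j$ may meet each other and may contain reserved residues.

We first show that vectors of lifts need very few colors.

\begin{lemma}\label{lem:words}
Let $U$ be ranked of height $h$ and let $M\ge1$.
The non-zero vectors in $U^M\subseteq\Z^M$ can be colored with $\lceil 2^{h+1}\ln(2M)\rceil$ colors so that every color class is sum-free.
\end{lemma}

\begin{proof}
Put $\varepsilon=2^{-h-1}$ and $\phi(u)=1-2^{-\rho(u)}$.
Then $\phi(0)=0$, and $1/2\le\phi(u)<1$ for $u\ne0$.
We claim that
\begin{equation}\label{eq:drift}
\phi(u)+\phi(v)\le2(1-\varepsilon)\,\phi(w)
\qquad\text{whenever } u,v,w\in U \text{ and } u+v=w.
\end{equation}
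This is clear if $u=v=0$.
Otherwise, by \eqref{eq:rank} and symmetry, we may assume that $\rho(u)\le\rho(w)-1$.
Then
\[
2\phi(w)-\phi(u)-\phi(v)
=2^{-\rho(u)}-2^{1-\rho(w)}+2^{-\rho(v)}
\ge2^{-\rho(v)}\ge2\varepsilon\ge2\varepsilon\,\phi(w),
\]
which proves the claim.

For a non-zero vector $\mathbf u\in U^M$, let $\Phi(\mathbf u)$ be the sum of $\phi$ over its coordinates, and give $\mathbf u$ the color
\[
\bigl\lfloor \varepsilon^{-1}\ln\bigl(2\Phi(\mathbf u)\bigr)\bigr\rfloor .
\]
Since $1\le2\Phi(\mathbf u)<2M$, at most $\lceil\varepsilon^{-1}\ln(2M)\rceil$ colors occur.

Suppose that $\mathbf u+\mathbf v=\mathbf w$ for non-zero $\mathbf u,\mathbf v,\mathbf w\in U^M$.
Adding \eqref{eq:drift} over all coordinates gives $\Phi(\mathbf u)+\Phi(\mathbf v)\le2(1-\varepsilon)\Phi(\mathbf w)$.
So one of the summands, say $\mathbf u$, satisfies
\[
\Phi(\mathbf u)\le(1-\varepsilon)\Phi(\mathbf w)\le e^{-\varepsilon}\Phi(\mathbf w).
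\]
Thus $\varepsilon^{-1}\ln(2\Phi(\mathbf u))\le\varepsilon^{-1}\ln(2\Phi(\mathbf w))-1$, and $\mathbf u$ and $\mathbf w$ have different colors.
\end{proof}

\begin{reptheorem}{thm:template}
If there is a ranked template of width $n$ and height $h$ with $b$ colors, then for every $M\ge1$,
\[
S\bigl(bM+\lceil 2^{h+1}\ln(2M)\rceil\bigr)\ge n^M-1 .
\]
Consequently, $\gamma\ge n^{1/b}$.
\end{reptheorem}

\begin{proof}
Let $1\le x\le n^M-1$ and put $x_0=x$.
For $i=0,1,\dots,M-1$ in turn, do the following.
\begin{itemize}
\item If the residue of $x_i$ modulo $n$ is not reserved, let $j$ be the least index such that it lies in $A_j$. Such an index exists by (T1). Give $x$ the color $(i,j)$ and stop.
\item If the residue is reserved, let $t_i(x)\in U$ be its lift and put $x_{i+1}=(x_i-t_i(x))/n$.
\end{itemize}
If $x$ is still uncolored after these $M$ steps, then we have obtained a vector
\[
t(x)=(t_0(x),\dots,t_{M-1}(x))\in U^M
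\qquad\text{with}\qquad
x\equiv\sum_{i=0}^{M-1}t_i(x)n^i \pmod{n^M}.
\]
This vector is non-zero because $n^M\nmid x$.
Give $x$ the color of $t(x)$ from Lemma~\ref{lem:words}, taken from a new palette.
In total we use at most $bM+\lceil2^{h+1}\ln(2M)\rceil$ colors.

Suppose that $x+y=z$ is a monochromatic solution.
If $x_i+y_i=z_i$ and the three residues are reserved, then $t_i(x)+t_i(y)\equiv t_i(z)\pmod n$, so (T2) gives
\begin{equation}\label{eq:linear}
t_i(x)+t_i(y)=t_i(z)
\qquad\text{and hence}\qquad
x_{i+1}+y_{i+1}=z_{i+1}.
\end{equation}

\emph{Case 1: the common color is a pair $(i,j)$.}
The residues met in steps $0,\dots,i-1$ were all reserved.
Induction using \eqref{eq:linear} gives $x_i+y_i=z_i$.
The residues of these three integers lie in $A_j$, which is impossible because $A_j$ is sum-free.

\emph{Case 2: the common color is from the new palette.}
Now \eqref{eq:linear} holds at every step, so $t(x)+t(y)=t(z)$.
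This contradicts Lemma~\ref{lem:words}.

\vspace{1ex}
\noindent
Hence every color class is sum-free, which proves the inequality.
For a fixed template the number of colors is $bM+O(\log M)$, so letting $M\to\infty$ gives $\gamma\ge n^{1/b}$.
\end{proof}

\begin{remark}
For $n=3$, $A_0=\{1\}$ and $U=\{0,-1\}$, the theorem gives Schur's bound $\gamma\ge3$.
\end{remark}

\section{Improved templates}\label{sec:templates}

We start with the smallest member of our family that beats the previous record.
Take $n=12$ and
\[
A_0=\{1,6,10\},\qquad A_1=\{7,8,9\},\qquad U=\{0,-1,2,3,4,5\}.
\]
Both $A_0$ and $A_1$ are sum-free in $\Z_{12}$, and (T1) is clear.
Condition (T2) holds because $|u+v-w|\le11$ for $u,v,w\in U$.
The solutions of $u+v=w$ in $U$ with $u,v\neq0$ are
\[
-1+3=2,\qquad -1+4=3,\qquad -1+5=4,\qquad 2+2=4,\qquad 2+3=5.
\]
So \eqref{eq:rank} holds with $\rho(-1)=1$, $\rho(2)=\rho(3)=2$ and $\rho(4)=\rho(5)=3$.

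Here $A_0$ consists of the residue $1$ together with the residues that are $2$ modulo $4$.
The only obstacle to this being sum-free is $1+1=2$, so we reserve $2$.
The general construction repeats this at every scale $4^j$, with alternating signs.

\begin{lemma}\label{lem:template}
For every $b\ge1$, there is a ranked template of width $3\cdot4^{b-1}$ and height $2b$ with $b$ colors.
\end{lemma}

\begin{proof}
All intervals in this proof are intervals of integers.
For $j\ge0$, define
\[
m_j=4^j,\qquad c_j=\frac{4^j-1}{3},\qquad \sigma_j=(-1)^j,\qquad I_j=[-c_j,c_j],
\]
and put $c_{-1}=0$.
We will often use the identities
\[
m_j=3c_j+1\qquad\text{and}\qquad c_{j+1}=m_j+c_j=4c_j+1 \qquad(j\ge0).
\]
Let $n=3m_{b-1}$.
For $0\le j\le b-2$, the integer $n/m_j$ is divisible by $4$, and we define
\[
X_j=\{\sigma_j\}\cup\{s\in\Z_{n/m_j}: s\equiv2 \pmod 4,\ s\ne2\sigma_j\}\subseteq\Z_{n/m_j}.
\]
Also let $X_{b-1}=\{\sigma_{b-1}\}\subseteq\Z_3$.
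The color classes are
\[
A_j=\{sm_j+e: s\in X_j,\ e\in I_j\}\subseteq\Z_n\qquad(0\le j\le b-1).
\]

To describe the reserved class, let
\[
a_j=c_{j-1}+c_j+1,\qquad J_j=[a_j,\,c_{j+1}],\qquad U_j=-\sigma_jJ_j,
\]
and let $U=\{0\}\cup U_0\cup\dots\cup U_{b-1}$.
The intervals $J_0,J_1,\dots$ are disjoint and appear in increasing order.
The first three sets are $U_0=\{-1\}$, $U_1=[2,5]$ and $U_2=[-21,-7]$.
Since $m_j-c_j=2c_j+1\ge a_j$ and $2m_j-c_j=5c_j+2=a_{j+1}$, while $m_j+c_j=c_{j+1}$ and $2m_j+c_j\le c_{j+2}$, we have
\begin{equation}\label{eq:blocks}
m_j+I_j\subseteq J_j\qquad\text{and}\qquad 2m_j+I_j\subseteq J_{j+1}.
\end{equation}

\emph{Step 1: each $A_j$ is sum-free.}
The set $X_{b-1}$ is sum-free in $\Z_3$.
For $j\le b-2$, every element of $X_j$ is $\sigma_j$ or $2$ modulo $4$.
The only solution of $s+s'\equiv s''\pmod 4$ with these residues is $\sigma_j+\sigma_j\equiv2$.
So a solution in $X_j$ must have $s=s'=\sigma_j$ and $s''=2\sigma_j$, but $2\sigma_j\notin X_j$.
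Hence $X_j$ is sum-free for every $j$.

Now suppose that
\[
(sm_j+e)+(s'm_j+e')\equiv s''m_j+e''\pmod n
\]
with $s,s',s''\in X_j$ and $e,e',e''\in I_j$.
Then $m_j$ divides $e+e'-e''$, whose absolute value is at most $3c_j<m_j$.
So $e+e'=e''$, and therefore $s+s'=s''$ in $\Z_{n/m_j}$, a contradiction.

\emph{Step 2: condition (T1).}
Let $x\in\Z$.
Suppose first that for some $j\le b-2$ we can write $x=sm_j+e$ with $s\equiv2\pmod4$ and $e\in I_j$.
If $s\not\equiv2\sigma_j\pmod{n/m_j}$, then the residue of $x$ lies in $A_j$.
Otherwise $x$ is congruent modulo $n$ to an element of $\sigma_j(2m_j+I_j)$.
By \eqref{eq:blocks}, this set is contained in $\sigma_jJ_{j+1}=U_{j+1}$.

Now suppose that there is no such $j$.
We claim that
\begin{equation}\label{eq:near}
x\in m_j\Z+I_j\qquad\text{for all }0\le j\le b-1.
\end{equation}
This is trivial for $j=0$.
If $j\le b-2$ and $x=sm_j+e$ with $e\in I_j$, then $s\equiv0,\pm1\pmod4$ by assumption.
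Hence $x$ is within $m_j+c_j=c_{j+1}$ of a multiple of $m_{j+1}$, and the claim follows by induction.

Adding a multiple of $n=3m_{b-1}$ to $x$ preserves \eqref{eq:near}.
So we may assume that $x\in\{0,\pm m_{b-1}\}+I_{b-1}$, and thus $|x|\le c_b$.
If $x=0$, then $x\in U$.
Otherwise choose $j\le b-1$ with $c_j<|x|\le c_{j+1}$, and use \eqref{eq:near} to write $x=sm_j+e$ with $e\in I_j$.
We have $s\ne0$ because $|x|>c_j$.
We also have $|s|m_j\le c_{j+1}+c_j=m_j+2c_j<2m_j$, so $s=\pm1$.
If $s=\sigma_j$, then the residue of $x$ lies in $A_j$.
If $s=-\sigma_j$, then $x\in U_j$ by \eqref{eq:blocks}.

\emph{Step 3: condition (T2).}
All elements of $U_{b-1}$ have the same sign and absolute value at most $c_b$.
All other elements of $U$ have absolute value at most $c_{b-1}$.
So one of $U$ and $-U$ is contained in $[-c_{b-1},c_b]$.
For $u,v,w\in U$, it follows that
\[
|u+v-w|\le2c_b+c_{b-1}=9c_{b-1}+2=n-1,
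\]
which gives (T2).

\emph{Step 4: the set $U$ is ranked of height $2b$.}
Put $\rho(0)=0$, and for $u\in U_j$ put
\[
\rho(u)=
\begin{cases}
2j+1, & \text{if } |u|<2a_j,\\
2j+2, & \text{if } |u|\ge2a_j.
\end{cases}
\]
Let $u,v\in U$ with $|u|\le|v|$ and $v\ne0$, and suppose that $w=u+v\in U$.
We show that $\rho(w)>\rho(u)$.
This is clear if $u=0$, so let $u\in U_i$ and $v\in U_j$, where $i\le j$.
\begin{itemize}
\item Suppose that $u$ and $v$ have the same sign.
Then $|w|>|v|$, so $w\in U_l$ for some $l\ge j$.
If $l>i$, then $\rho(w)>\rho(u)$.
Otherwise $i=j=l$.
In that case $|w|\ge2a_j$, while $2|u|\le|w|\le c_{j+1}<4a_j$.
So $\rho(w)=2j+2$ and $\rho(u)=2j+1$.

\item Suppose that $u$ and $v$ have opposite signs.
Then $i<j$, so $|u|\le c_j$ and
\[
|w|=|v|-|u|\ge a_j-c_j>c_{j-1}.
\]
Moreover, $w$ has the sign of $v$, so $w\in U_l$ for some $l\equiv j\pmod2$.
If $l\le j-2$, then $|w|\le c_{l+1}\le c_{j-1}$, which is false.
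Hence $l\ge j>i$, and $\rho(w)>\rho(u)$.
\end{itemize}
This proves \eqref{eq:rank} and completes the proof.
\end{proof}

\begin{reptheorem}{thm:main}
As $k\to\infty$,
\[
S(k)\ge 4^{\,k-O(k/\log k)}.
\]
In particular, $\gamma\ge4$.
\end{reptheorem}

\begin{proof}
Let $k$ be large, and put
\[
b=\bigl\lfloor\tfrac14\log_2k\bigr\rfloor,\qquad
E=\bigl\lceil2\sqrt k\,\ln(2k)\bigr\rceil,\qquad
M=\left\lfloor\frac{k-E}{b}\right\rfloor .
\]
Then $1\le M\le k/b$ and $2^{2b+1}\le2\sqrt k$, so
\[
bM+\lceil2^{2b+1}\ln(2M)\rceil\le bM+E\le k.
\]
Applying Theorem~\ref{thm:template} to the template of Lemma~\ref{lem:template} gives
\[
S(k)+1\ge\bigl(3\cdot4^{b-1}\bigr)^M\ge4^{bM-M}\ge4^{\,k-E-b-k/b}.
\]
The theorem follows, since $E+b+k/b=O(k/\log k)$.
\end{proof}

\subsection{Small values}

The table compares our widths with those of the templates in \cite{Ageron}.
In both rows, $b$ counts the colors other than the special or reserved one.
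\[
\begin{array}{l|ccccc}
b & 1 & 2 & 3 & 4 & 5\\ \hline
\text{width in \cite{Ageron}} & 3 & 10 & 33 & 111 & 380\\
\text{width in Lemma~\ref{lem:template}} & 3 & 12 & 48 & 192 & 768\\
\text{our bound on }\gamma & 3 & 3.46 & 3.63 & 3.72 & 3.77
\end{array}
\]
The earlier templates need no additional palette, so they remain the better choice when the total number of colors is small.

\section{Connection to Rado numbers}\label{sec:rado}

For the equation $x+2y=z$ we again reserve a class, lift it, and color the lifts by a single statistic.
This time the statistic is the squared Euclidean length, as in Behrend's construction~\cite{Behrend}.
We use the version of that construction on a torus due to Green and Wolf~\cite{GW}.

\begin{reptheorem}{thm:rado}
For every integer $d\ge2$, we have $S'(5d)\ge\lfloor (d/2)^{d/2}\rfloor$.
Hence $S'(k)\ge k^{(1/10-o(1))k}$.
\end{reptheorem}

\begin{proof}
Let $N=\lfloor(d/2)^{d/2}\rfloor$.
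For $\theta\in(\R/\Z)^d$ and a positive integer $x$, let $t(x)$ be the representative of $2x\theta$ in $[-1/2,1/2)^d$.
If $\theta$ is uniformly random, then so is each $t(x)$.
A Euclidean ball of radius $1/4$ in $\R^d$ has volume at most $(2\pi e/(16d))^{d/2}<(2/d)^{d/2}$.
By the union bound, we can fix $\theta$ such that
\begin{equation}\label{eq:long}
\|t(x)\|_2\ge1/4\qquad\text{for all }1\le x\le N.
\end{equation}

Split $\R/\Z$ into four half-open arcs of length $1/4$, and color each $x\in\{1,\dots,N\}$ as follows.
If $|t_i(x)|\ge1/4$ for some $i$, take the least such $i$, and color $x$ by the pair consisting of $i$ and the arc that contains $x\theta_i$.
Otherwise $x$ is reserved, and we give it the color $\lfloor16\|t(x)\|_2^2\rfloor\in\{0,\dots,d-1\}$.
This uses at most $5d$ colors.
Suppose that $x+2y=z$ is a monochromatic solution.

\emph{Case 1: the common color is a pair with index $i$.}
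Then $x\theta_i$ and $z\theta_i$ lie in the same arc.
So $2y\theta_i=z\theta_i-x\theta_i$ has distance less than $1/4$ from $0$, contradicting $|t_i(y)|\ge1/4$.

\emph{Case 2: $x$, $y$ and $z$ are reserved.}
The coordinates of $t(x)+2t(y)-t(z)$ are integers of absolute value less than $1$, so this vector is zero.
Let $w=t(x)+t(y)$.
Its coordinates lie in $(-1/2,1/2)$, so $w=t(x+y)$.
Since $t(x)=w-t(y)$ and $t(z)=w+t(y)$, the parallelogram law gives
\[
2\|w\|_2^2=\|t(x)\|_2^2+\|t(z)\|_2^2-2\|t(y)\|_2^2<\frac2{16}.
\]
As $x+y<z\le N$, this contradicts \eqref{eq:long}.

\vspace{1ex}
\noindent
Thus $S'(5d)\ge N$.
The second statement follows by taking $d=\lfloor k/5\rfloor$.
\end{proof}

\section{Further directions}\label{sec:conclusion}

\subsection{Schur numbers}

The bounds now stand at
\[
(4-o(1))^k\le S(k)=O(k!),
\]
and the question of Erd\H{o}s remains open.
We have not tried to optimize ranked templates by computer.
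By Theorem~\ref{thm:template}, a single example that answers the next problem would show that $\gamma>4$.

\begin{problem}
Is there a ranked template with $b$ colors and width greater than $4^b$, for some $b$?
\end{problem}

The error term in Theorem~\ref{thm:main} has two sources: the factor $3/4$ lost in every digit, and the palette of Lemma~\ref{lem:words}.
Reducing them could make the construction useful for moderate $k$.

\begin{problem}
Is there a constant $c>0$ such that $S(k)\ge c\cdot4^k$ for all $k$?
\end{problem}

\subsection{Other equations}

Theorem~\ref{thm:rado} and the bound of Sanders~\cite{Sanders} place $\log S'(k)$ between $\Omega(k\log k)$ and $k^{2+o(1)}$.

\begin{problem}
Is it true that $S'(k)=k^{\Theta(k)}$?
\end{problem}

\end{document}
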